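\documentclass[12pt,leqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\renewcommand\thesubsection{\thesection.\Alph{subsection}}

\newtheorem{mainthm}{Theorem}
\newtheorem*{conj}{Conjecture}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Rep}{\operatorname{Rep}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\ind}{\operatorname{c-Ind}}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\CC}{\mathbb C}
\newcommand{\bK}{\bar K}
\newcommand{\tG}{\tilde G}
\newcommand{\tM}{\tilde M}
\newcommand{\hG}{\hat G}
\newcommand{\ts}{\tilde\sigma}
\newcommand{\ttau}{\tilde\tau}
\newcommand{\fZ}{\mathfrak Z}
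\newcommand{\fE}{\mathfrak E}
\newcommand{\fs}{\mathfrak s}
\newcommand{\cB}{\mathcal B}
\newcommand{\cH}{\mathcal H}
\newcommand{\tH}{\tilde{\mathcal H}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\La}{\Lambda}

\begin{document}

\title{On the blocks and the integral Bernstein centre of $p$-adic special linear groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the blocks of the category of smooth representations of $\SL_n(F)$ over $\overline{\mathbb F}_\ell$, over its ring of Witt vectors and over $\overline{\ZZ}[1/p]$, for every $p$-adic field $F$, every $n$ and every prime $\ell\ne p$.
We also compute the integral Bernstein centre of $\SL_n(F)$ and prove the $\ell$-adic form of the local Langlands in families conjecture for this group.
\end{abstract}

\section{Introduction}

A basic problem in the modular representation theory of a reductive $p$-adic group $G$ is to split its category of smooth representations into indecomposable pieces.
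Let $F$ be a finite extension of $\mathbb Q_p$ with residue field of order $q$, and let $G$ be the group of $F$-points of a connected reductive group.
For a commutative $\ZZ[1/p]$-algebra $R$, we write $\Rep_R(G)$ for the category of smooth $R[G]$-modules and $\fZ_R(G)$ for its centre.
A \emph{block} is an indecomposable direct factor of $\Rep_R(G)$, or equivalently a primitive idempotent of $\fZ_R(G)$.
The blocks over $\CC$ were found by Bernstein \cite{Be84}.

We fix a prime $\ell\neq p$, put $k=\overline{\mathbb F}_\ell$ and $\La=W(k)$, and let $\bK$ be an algebraic closure of the fraction field $K$ of $\La$.
The problem of finding the blocks over $k$ and $\La$ is tied to the following \emph{local Langlands in families} conjecture from \cite{DHKM24}.
We state it over $\La$ (with $\sqrt q$ adjoined if the normalisation requires it) for split $G$.
Here $\cP(\hG)$ is the moduli scheme of Langlands parameters and $\Gamma$ is a Gelfand--Graev representation of $G$.

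\begin{conj}[Dat--Helm--Kurinczuk--Moss]
There is a ring homomorphism $\cO(\cP(\hG))^{\hG}\to\fZ_\La(G)$ interpolating the semisimple local Langlands correspondence, and its composite with $\fZ_\La(G)\to\End_G(\Gamma)$ is an isomorphism.
\end{conj}

For $\GL_n(F)$, the blocks are due to Vign\'eras \cite{Vi98} over $k$ and to Helm \cite{He16a} over $\La$, and the conjecture is a theorem of Helm and Moss \cite{HM18}.
The blocks of its inner forms over $k$ were found by S\'echerre and Stevens \cite{SS16}.
For several families of classical groups, the conjecture is proved in \cite{DHKM24} after inverting finitely many primes, and the blocks over $\overline\ZZ[1/p]$ are studied in \cite{HKSS}.
See \cite{La23,DL} for results in depth zero.
Fargues and Scholze \cite{FS} construct a homomorphism $\cO(\cP(\hG))^{\hG}\to\fZ_\La(G)$ under an assumption on $\ell$ which, for $\SL_n$, reads $\ell\nmid n$.

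From now on $G=\SL_n(F)$ and $\tG=\GL_n(F)$, with $n\ge2$.
The closest earlier work is that of Cui.
She decomposed $\Rep_k(G)$ according to the supercuspidal support in $\tG$, observed that the factors need not be blocks, and found the blocks of the supercuspidal part \cite{Cu22}.
She then obtained the blocks of $\Rep_k(G)$ by type theory under a tameness assumption on $p$ \cite{Cu}.
As far as we know, neither the blocks for small $p$ nor the ring $\fZ_\La(G)$ have been determined.
We treat all $p$, $n$ and $\ell\ne p$.

Our starting point is a result on finite groups.
Feng, Li and Zhang \cite[\S 6]{FLZ} count the $2$-blocks of $\SL_n(\pm q)$ covered by a block of $\GL_n(\pm q)$.
They restrict the canonical character of a local subgroup and show that the normaliser does not fuse its constituents.
The count then becomes the number of determinant twists of odd order that fix every elementary divisor.
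We ask the same question for $G$, and our count has a similar form, with supercuspidal representations of Levi subgroups in place of canonical characters.
The Brauer correspondence is not available for $G$, and we replace it by an integrality criterion based on the degenerate Whittaker models of Zelevinsky \cite{Ze80}.

We view a smooth character $\chi$ of $F^\times$ as a character of any general linear group through the determinant.
For an irreducible supercuspidal $\bK$-representation $\ts=\rho_1\boxtimes\cdots\boxtimes\rho_r$ of a Levi subgroup of $\tG$, put
\[
X(\ts)=\{\,\chi:F^\times\to\bK^\times \mid \rho_i\otimes\chi\cong\rho_i\text{ for all }i\,\},\qquad N(\ts)=\bigcap_{\chi\in X(\ts)}\ker\chi .
\]
Central characters show that $N(\ts)\supseteq F^{\times n}$.
The blocks of $\tG$ over $k$ and over $\La$ correspond to each other.
For such a block $B$, let $X_B$ be the intersection of the groups $X(\ts)$, where $\ts$ runs through the cuspidal supports of the irreducible $\bK$-representations in $B$.
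Let $N_B=\bigcap_{\chi\in X_B}\ker\chi$, which is the group generated by the corresponding $N(\ts)$.
We say that $B$ \emph{covers} a block $b$ of $G$ if the restriction of some object of $B$ has a non-zero component in $b$.

\begin{mainthm}\label{blocks}
Let $R=k$ or $\La$.
Then $\Rep_R(G)$ is the direct product of its blocks, and every block is covered by a block $B$ of $\tG$, unique up to twist.
The group $\tG$ permutes the blocks covered by $B$ transitively, with stabiliser $\det^{-1}(N_B)$.
In particular, $B$ covers exactly $|X_B|$ blocks.
\end{mainthm}

This comes from a description of the whole centre.
An element $z\in\fZ_\La(\tG)$ acts on the representation parabolically induced from $\ts$ by a scalar $z(\ts)$.
Let $\fE$ be the ring of those $z$ with $z(\ts\otimes\chi)=z(\ts)$ for all $\ts$ and $\chi$.

\begin{mainthm}\label{centre}
The ring $\fZ_\La(G)$ is isomorphic to the ring of families $(z_a)_{a\in F^\times}$ in $\fE$ such that
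\[
z_a(\ts)=z_{ah}(\ts)\quad\text{for all $\ts$, all $a\in F^\times$ and all $h\in N(\ts)$.}
\]
\end{mainthm}

The constant families account for the Galois side.

\begin{mainthm}\label{llif}
The above conjecture holds for $\SL_n(F)$ and every prime $\ell\ne p$.
The homomorphism identifies $\cO(\cP(\PGL_n))^{\PGL_n}$ with $\fZ_\La(G)^{\tG}$.
\end{mainthm}

Letting $\ell$ vary, we obtain the blocks over the ring $\overline\ZZ[1/p]\subset\CC$, where $\overline\ZZ$ is the ring of algebraic integers.

\begin{mainthm}\label{allprimes}
Theorem \ref{blocks} also holds for $R=\overline\ZZ[1/p]$, when $X_B$ and $N_B$ are defined by means of the complex representations in a block $B$ of $\Rep_R(\tG)$.
\end{mainthm}

In Theorem \ref{formula} we compute the group $X_B$ of Theorem \ref{blocks} in terms of the Weil group.
It depends on multiplicities as well as on the supercuspidal representations involved, so one block of $\Rep_k(G)$ can contain several inertial classes of supercuspidal pairs; see Remark \ref{example}.

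\vspace{2ex}
Section \ref{sec:criterion} contains the integrality criterion and two lemmas on idempotents.
Whittaker data and the passage from $\tG$ to $G$ are the subject of Section \ref{sec:linear}.
Theorems \ref{blocks}, \ref{centre} and \ref{allprimes} are proved in Section \ref{sec:main}, and Theorem \ref{llif} in Section \ref{sec:llif}.
Section \ref{sec:number} gives the explicit classification.

\section{A criterion for integrality in the Bernstein centre}\label{sec:criterion}

All representations are smooth, and our general reference is \cite{Vi96}.
Let $\cH_R=C_c^\infty(G,R)$, with $G$ acting by left translation, and put $\cH=\cH_\La$.
Every object of $\Rep_R(G)$ is a quotient of a direct sum of copies of $\cH_R$.
The centre $\fZ_R(G)$ is the ring of endomorphisms of $\cH_R$ commuting with left and right translations.
Hence
\[
\fZ_\La(G)=\{\,z\in\fZ_{\bK}(G)\mid z\cH\subseteq\cH\,\}.
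\]
We use $\tH_R$ and $\tH$ in the same way for $\tG$.

We fix square roots of $q$ in $\bK$ and $k$, and write $i_P$ and $r_P$ for normalised parabolic induction and restriction.
Since $\bK\cong\CC$, the results of \cite{Be84} apply over $\bK$.
Thus $\Rep_{\bK}(G)$ is a product of \emph{components}, indexed by the inertial classes $\fs=[M,\sigma]$ of supercuspidal pairs.
An element $z\in\fZ_{\bK}(G)$ acts on $i_P\sigma$ by a scalar $z(\sigma)$.
Its image in the centre of $\fs$ is determined by the scalars $z(\sigma\otimes\nu)$ for $\nu$ unramified.
Only finitely many components have non-zero vectors fixed by a given open subgroup.

Testing integrality on lattices in modules which detect the whole category is an idea we take from Helm \cite{He16a}.
The following version uses exact functors.

\begin{thm}\label{criterion}
Let $(J_j)$ be a family of exact functors from $\Rep_\La(G)$ to $\La$-modules such that no non-zero object is killed by all of them.
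Let $z\in\fZ_{\bK}(G)$.
Assume that for every $j$ there is $z_j\in\fZ_\La(G)$ with $J_j\bigl((z-z_j)\cH_{\bK}\bigr)=0$.
Then $z\in\fZ_\La(G)$.
\end{thm}

\begin{proof}
Let $Y$ be the image of $z\cH$ in $\cH_{\bK}/\cH$.
As $z_j\cH\subseteq\cH$, it is also the image of $(z-z_j)\cH$, so it is a subquotient of $(z-z_j)\cH_{\bK}$.
Hence $J_j(Y)=0$ for all $j$, and $Y=0$.
\end{proof}

The next two lemmas will be used to pass from $\La$ to $k$.
Call a representation of a Levi subgroup $M$ \emph{regular} if it has a central character which is fixed by no non-trivial element of $N_G(M)/M$.

\begin{lem}\label{induced}
Let $\sigma$ be an irreducible cuspidal representation of $M$ over an algebraically closed field $L$ of characteristic different from $p$.
\begin{enumerate}[\rm(i)]
\item If $\sigma$ is regular, then $\End_G(i_P\sigma)=L$.
\item If $L=k$, then every idempotent of $\fZ_k(G)$ acts on $i_P\sigma$ as $0$ or $1$.
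\end{enumerate}
\end{lem}

\begin{proof}
By the geometric lemma, $r_Pi_P\sigma$ has a filtration with quotients ${}^w\sigma$ for $w\in N_G(M)/M$.
If $\sigma$ is regular, only one of them has the central character of $\sigma$.
So (i) follows from Frobenius reciprocity.

For (ii), let $M^0$ be generated by the compact subgroups of $M$, and let $A=k[M/M^0]$, a Laurent polynomial ring.
Let $\nu:M\to A^\times$ be the tautological character and $L'$ an algebraic closure of the fraction field of $A$.
The group $N_G(M)/M$ acts faithfully on the image of $Z(M)$ in $M/M^0$, so $\sigma_{L'}\otimes\nu$ is regular.
By (i), an idempotent of $\fZ_k(G)$ acts as $0$ or $1$ on $i_P(\sigma_{L'}\otimes\nu)$.
The same is then true on the submodule $i_P(\sigma_A\otimes\nu)$ and on its quotient $i_P\sigma$.
\end{proof}

\begin{lem}\label{lattice}
Let $K'/K$ be a finite extension with ring of integers $\La'$ and uniformiser $\varpi$.
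Let $V$ be a $K'$-representation of $G$ with $\End_G(V)=K'$, and let $L\subset V$ be an admissible $\La'[G]$-lattice.
Then every idempotent $e\in\fZ_k(G)$ acts on $L/\varpi L$ as $0$ or $1$, and this scalar does not depend on $L$.
\end{lem}

\begin{proof}
For an open pro-$p$ subgroup $C$, let $A_C$ be the Hecke algebra of $(G,C)$ over $\La'$.
The element $e$ gives a central idempotent of $A_C/\varpi A_C$, which lifts uniquely to a central idempotent of $A_C/\varpi^mA_C$ for each $m$.
By uniqueness these lifts are compatible as $m$ and $C$ vary.
Each $L^C$ is finitely generated over $\La'$, hence complete.
So we obtain an idempotent $G$-endomorphism of $L$ which lifts $e$ and is functorial in $L$.
It is $0$ or $1$ because $\End_G(V)=K'$.
Two lattices are compared through their intersection.
\end{proof}

\section{General and special linear groups}\label{sec:linear}

Let $U$ be the group of upper unitriangular matrices and fix a non-trivial character $\psi:F\to\La^\times$.
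For $a\in F^\times$ and $I\subseteq\{1,\dots,n-1\}$ put $t_a=\operatorname{diag}(a,1,\dots,1)$ and
\[
\psi_I(u)=\psi\Bigl(\sum_{i\in I}u_{i,i+1}\Bigr),\qquad \psi_{a,I}(u)=\psi_I(t_aut_a^{-1}).
\]
We write $J_{a,I}(V)$ for the $(U,\psi_{a,I})$-coinvariants of $V$.
The functor $J_{a,I}$ is exact and commutes with direct sums.
We drop $I$ from the notation when $I=\{1,\dots,n-1\}$.

The letter $\tM$ denotes a standard Levi subgroup of $\tG$, and $M=\tM\cap G$.
A representation of $M$ is \emph{$a$-generic} if its $(U\cap M,\psi_a)$-coinvariants are non-zero.

Integration over $U$ identifies $J_a(\cH)$, on which $G$ acts by right translation, with a Gelfand--Graev representation of $G$.
Every Gelfand--Graev representation arises in this way.
The action of the centre on $J_a(\cH)$ that comes from $\cH$ differs from its natural action on this representation by the involution induced by $g\mapsto g^{-1}$.
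This involution is an automorphism of the centre, and in the case of $\tG$ it preserves $\fE$.
So we may always use the first action.
With this convention, the results we need about $\tG$ read as follows.

\begin{thm}[Vign\'eras, Helm]\label{GLn}
\begin{enumerate}[\rm(i)]
\item The category $\Rep_\La(\tG)$ is a product of blocks $B$, indexed by the inertial classes of supercuspidal pairs over $k$.
The $k$-representations in $B$ form a block of $\Rep_k(\tG)$.
Twisting by $\chi:F^\times\to\bK^\times$ permutes the blocks, and the permutation depends only on the reduction modulo $\ell$ of $\chi$ restricted to the units.
\item The $\tG$-module $J_a(\tH)$ is projective, and $\fZ_\La(\tG)\to\End_{\tG}(J_a(\tH))$ is an isomorphism.
\end{enumerate}
\end{thm}

For (i) see \cite{Vi98,He16a}, and for (ii) see \cite[\S 5]{He16b}.
Let $e_B$ be the idempotent of $B$.
For an orbit $\cB$ of blocks under twisting, put $e_\cB=\sum_{B\in\cB}e_B$.
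By (i), the idempotents of $\fE$ are the sums of the $e_\cB$.

\begin{lem}\label{conservative}
Let $V$ be a non-zero $\La[M]$-module.
Then the $(U\cap M,\psi_{a,I})$-coinvariants of $V$ are non-zero for some $a$ and $I$.
In particular, a non-zero cuspidal representation of $M$ is $a$-generic for some $a$.
\end{lem}

\begin{proof}
A non-zero module for $\GL_m(F)$ has a non-zero Bernstein--Zelevinsky derivative of positive order; see \cite{BZ77}, and \cite[\S 3.1]{EH14} for coefficients in $\La$.
Iterating, we see that the non-zero $\tM$-module $\ind_M^{\tM}V$ has non-zero $(U\cap M,\psi_I)$-coinvariants for some $I$.
As an $M$-module, $\ind_M^{\tM}V$ consists of the compactly supported sections of a sheaf on $\tM/M=F^\times$ whose stalks are the conjugates of $V$ by the $t_a$.
Coinvariants commute with taking stalks, and this gives the first assertion.
If $V$ is cuspidal, then $I$ must contain all simple roots of $M$.
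\end{proof}

Let $\ts$ be an irreducible supercuspidal $\bK$-representation of $\tM$.
We recall some facts from \cite{GK82,Ta92}.
The restriction of $\ts$ to $M$ is a multiplicity-free sum of $|X(\ts)|$ irreducible supercuspidal representations.
They are permuted transitively by $\tM$, with stabiliser $\det^{-1}(N(\ts))$.
Every irreducible supercuspidal representation of $M$ occurs in this way, for a $\ts$ which is unique up to twist.
By the uniqueness of Whittaker models, exactly one constituent $\sigma_a$ is $a$-generic, and
\begin{equation}\label{constituents}
\sigma_a\cong\sigma_b\iff b\in aN(\ts).
\end{equation}
The next lemma shows that the normaliser does not fuse these constituents.
It is the counterpart of the splitting lemma in \cite[\S 6.A]{FLZ}.

\begin{lem}\label{split}
Let $g\in G$ conjugate $M$ to a standard Levi subgroup $M'$.
A representation $\tau$ of $M$ is $a$-generic if and only if ${}^g\tau$ is $a$-generic.
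\end{lem}

\begin{proof}
We have $g\in w\tM$ for a matrix $w$ which permutes the diagonal blocks of $\tM$.
This matrix carries $(U\cap M,\psi_1)$ to $(U\cap M',\psi_1)$.
If $\det w=-1$, then some block has odd size, and we multiply $w$ by the central element of $\tM$ which is $-1$ on that block and $1$ elsewhere.
So we may assume that $w\in G$.
Now $w'=t_a^{-1}wt_a$ lies in $G\cap w\tM=gM$ and carries $(U\cap M,\psi_a)$ to $(U\cap M',\psi_a)$.
Since ${}^g\tau\cong{}^{w'}\tau$, the lemma follows.
\end{proof}

Unramified characters are trivial on $U\cap M$.
So it makes sense to call a component $[M,\sigma]$ \emph{$a$-generic} if $\sigma$ is $a$-generic.
By \eqref{constituents}, the component $[M,\sigma_a]$ is $b$-generic exactly when $b\in aN(\ts)$.

\begin{prop}\label{generic}
\begin{enumerate}[\rm(i)]
\item Let $\tau$ be a representation of $M$ over $\bK$ or $k$.
Then $J_a(i_P\tau)\neq0$ if and only if $\tau$ is $a$-generic.
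\item If a component $\fs$ is not $a$-generic, then $J_{a,I}$ vanishes on $\fs$ for every $I$.
\item If $z\in\fZ_{\bK}(G)$ kills $J_a(\cH_{\bK})$, then $z$ vanishes on every $a$-generic component.
Likewise, $\fZ_{\bK}(\tG)$ acts faithfully on $J_a(\tH_{\bK})$.
\end{enumerate}
\end{prop}

\begin{proof}
By Rodier's heredity theorem, $J_a(i_P\tau)$ is isomorphic to the space of $(U\cap M',\psi_a)$-coinvariants of ${}^g\tau$, for some $g\in G$ which conjugates $M$ to a standard Levi subgroup $M'$.
This is a case of the geometric lemma \cite[5.2]{BZ77} and holds for all smooth $\tau$; see also \cite{BH03}.
So (i) follows from Lemma \ref{split}.
The same argument applies with a standard Levi subgroup in place of $G$.

For (ii), every object of $\fs$ embeds in a finite sum of representations $i_P\tau$, where $(M,\sigma)$ represents $\fs$ and $\tau$ lies in the component of $M$ containing $\sigma$.
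On $M^0$, such a $\tau$ is a direct sum of constituents of $\sigma|_{M^0}$, so it is not $a$-generic.
Let $P_I$ be the standard parabolic subgroup attached to $I$, with Levi subgroup $M_I$.
Then $J_{a,I}(i_P\tau)$ is the space of $(U\cap M_I,\psi_a)$-coinvariants of $r_{P_I}i_P\tau$.
The latter representation has a filtration whose quotients are induced to $M_I$ from conjugates ${}^g\tau$ on standard Levi subgroups.
These conjugates are not $a$-generic by Lemma \ref{split}.
So $J_{a,I}(i_P\tau)=0$ by (i) for $M_I$.

For (iii), the element $z$ kills $J_a(V)$ for every $V$ in $\Rep_{\bK}(G)$.
If $\sigma$ is $a$-generic, then $J_a(i_P(\sigma\otimes\nu))\ne0$ for all unramified $\nu$, so $z(\sigma\otimes\nu)=0$.
The argument for $\tG$ is the same, since every $\ts$ is generic.
\end{proof}

We can now descend Theorem \ref{GLn} to $G$.

\begin{prop}\label{descent}
\begin{enumerate}[\rm(i)]
\item There is a homomorphism $\fE\to\fZ_\La(G)$ such that each $z\in\fE$ and its image act in the same way on every $\tG$-module.
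\item For each $a$, the resulting map $\fE\to\End_G(J_a(\cH))$ is an isomorphism.
\item For each $a$ and $\cB$, the $G$-module $e_\cB J_a(\cH_k)$ is non-zero and indecomposable.
\end{enumerate}
\end{prop}

\begin{proof}
Multiplication by functions of the determinant exhibits $\tH$ as the module of compactly supported sections of a sheaf on $F^\times$.
Its stalk at $b$ is $C_c^\infty(Gt_b,\La)$, which right translation identifies with the left $G$-module $\cH$.
It follows that $J_a(\tH)=\ind_G^{\tG}J_a(\cH)$ for the action by right translation.

Let $m_\chi$ denote multiplication by $\chi\circ\det$.
Conjugation by $m_\chi$ induces twisting on $\fZ_{\bK}(\tG)$, so $\fE$ consists of the elements of $\fZ_\La(\tG)$ that commute with all $m_\chi$.
On a compact subset of $F^\times$, every locally constant function is a $\bK$-linear combination of smooth characters.
Hence $z\in\fE$ commutes with multiplication by all locally constant functions of the determinant, and so acts on the stalks.
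On the stalk $\cH$ at $1$ it defines an element $z_G\in\fZ_\La(G)$.
As $z$ commutes with right translations, $z$ and $z_G$ agree on every stalk.
They therefore agree on $\tH$, and on every $\tG$-module.
This proves (i).

If $z\in\fE$ kills $J_a(\cH)$, then it kills $J_a(\tH)$, so $z=0$ by Theorem \ref{GLn}(ii).
Conversely, let $f\in\End_G(J_a(\cH))$.
By the same theorem, the endomorphism $\ind f$ of $J_a(\tH)$ is given by some $z\in\fZ_\La(\tG)$.
It commutes with every $m_\chi$, so $z$ and $m_\chi zm_\chi^{-1}$ agree on $J_a(\tH_{\bK})$.
They are equal by Proposition \ref{generic}(iii).
Thus $z\in\fE$, and $z$ acts on the stalk $J_a(\cH)$ as $f$.
This proves (ii).

By projectivity, the endomorphism ring of $e_BJ_a(\tH_k)$ is $e_B\fZ_\La(\tG)\otimes k$.
An idempotent of this ring acts centrally on a block of $\Rep_k(\tG)$, hence as $0$ or $1$.
So $e_BJ_a(\tH_k)$ is indecomposable.
It is non-zero because $e_BJ_a(\tH)$ is a non-zero summand of a free $\La$-module.
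In particular $e_\cB J_a(\cH_k)\neq0$.
Let $f$ be an idempotent endomorphism of $e_\cB J_a(\cH_k)$.
Then $\ind f$ is the sum of the $e_B$ over a subset of $\cB$.
This subset is stable under twisting, because $\ind f$ commutes with $m_\chi$ for all $\chi:F^\times\to k^\times$.
So it is empty or equal to $\cB$, and $f$ is $0$ or $1$.
\end{proof}

From now on we use the same letter for an element of $\fE$ and its image in $\fZ_\La(G)$.
Since $i_P\sigma_a$ is a summand of the restriction of the representation induced from $\ts$, we have $z(\sigma_a)=z(\ts)$ for $z\in\fE$.

\section{The centre and the blocks of $\SL_n(F)$}\label{sec:main}

\begin{proof}[Proof of Theorem \ref{centre}]
Let $z\in\fZ_\La(G)$.
By Proposition \ref{descent}(ii), there is a unique $z_a\in\fE$ which acts on $J_a(\cH)$ as $z$ does.
The map $z\mapsto(z_a)$ is a ring homomorphism.
By Proposition \ref{generic}(iii), $z=z_a$ on every $a$-generic component.
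Each component is $a$-generic for some $a$, so the map is injective.
If $h\in N(\ts)$, then $\sigma_a$ is both $a$-generic and $ah$-generic, and hence
\[
z_a(\ts)=z(\sigma_a)=z_{ah}(\ts).
\]

Conversely, let $(z_a)$ be a family as in the theorem.
Suppose that the component $\fs=[M,\sigma_a]$ is also $b$-generic, so that $b\in aN(\ts)$.
Every unramified character of $M$ extends to an unramified character $\nu$ of $\tM$, and $N(\ts\otimes\nu)=N(\ts)$.
So $z_a$ and $z_b$ agree on $\fs$.
We may therefore define $z\in\fZ_{\bK}(G)$ by requiring that $z=z_a$ on every $a$-generic component.

The module $(z-z_a)\cH_{\bK}$ lies in the components which are not $a$-generic.
By Proposition \ref{generic}(ii), it is killed by $J_{a,I}$ for every $I$.
By Lemma \ref{conservative}, Theorem \ref{criterion} applies to the functors $J_{a,I}$, and it gives $z\in\fZ_\La(G)$.
Finally $z-z_a$ kills $J_a(\cH)\subset J_a(\cH_{\bK})$, so $z$ maps to the given family.
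\end{proof}

Conjugation by $t_b$ exchanges the functors $J_a$ and $J_{ab}$.
Hence $\tG/G=F^\times$ acts on the families $(z_a)$ by translation of the index.

\begin{proof}[Proof of Theorem \ref{blocks}]
First let $R=\La$.
By Theorem \ref{centre}, an idempotent of $\fZ_\La(G)$ is a family $(z_a)$ of sums of the $e_\cB$.
It is described by the sets $S_\cB=\{a\mid z_ae_\cB=e_\cB\}$.
For $B\in\cB$, the condition in Theorem \ref{centre} says that $S_\cB$ is stable under all $N(\ts)$ with $\ts$ belonging to $B$, that is, under $N_B$.
So the primitive idempotents are indexed by the pairs $(\cB,aN_B)$.
Those with a given $\cB$ add up to $e_\cB$, and $\tG$ permutes them transitively with stabiliser $\det^{-1}(N_B)$.

All but finitely many of these idempotents kill the vectors fixed by a given open pro-$p$ subgroup.
So $\Rep_\La(G)$ is the product of the corresponding blocks.
On the restriction of an object of $B\in\cB$, the idempotent $e_\cB$ acts as $1$.
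By transitivity, $B$ covers precisely the blocks below $e_\cB$.

Now let $R=k$.
The blocks just found reduce to non-zero orthogonal idempotents of $\fZ_k(G)$.
It suffices to show that these are primitive, that is, that there are at most $|X_B|$ blocks below $e_\cB$ over $k$.
Let $e\le e_\cB$ be an idempotent of $\fZ_k(G)$.
By Proposition \ref{descent}(iii), it acts on $e_\cB J_a(\cH_k)$ as $0$ or $1$.
Let $S(e)$ be the set of those $a$ for which it acts as $1$.
Orthogonal idempotents give disjoint sets, and $S(e_\cB-e)$ is the complement of $S(e)$.
Conjugation by $\tG$ translates $S(e)$.
In particular $S(e)$ is a union of cosets of $F^{\times n}$.

We claim that $S(e)\neq\emptyset$ if $e\ne0$.
Choose an irreducible $k$-representation on which $e$ acts as $1$, and embed it in $i_P\sigma$ with $\sigma$ irreducible and cuspidal.
By Lemma \ref{induced}(ii), $e$ acts as $1$ on $i_P\sigma$.
By Lemma \ref{conservative} and Proposition \ref{generic}(i), $J_a(i_P\sigma)\ne0$ for some $a$.
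Hence $e$ does not kill $J_a(\cH_k)$, and $a\in S(e)$.

As $F^\times/F^{\times n}$ is finite, $e_\cB$ is therefore a finite sum of primitive idempotents, whose sets $S(e)$ partition $F^\times$.
So $F^\times$ permutes these idempotents transitively, with a common stabiliser $N'$.
It remains to prove that $N(\ts)\subseteq N'$ for every $\ts$ belonging to $B$.

After an unramified twist, we may assume that the central character of $\ts$ is integral and that $\sigma_1$ is regular.
Then $\ts$, and hence $\sigma_1$, has an admissible lattice over a finite extension of $\La$ (see \cite[II.4]{Vi96}).
The same is true of $V=i_P\sigma_1$, whose endomorphisms are scalar by Lemma \ref{induced}(i).
By Lemma \ref{lattice}, the reductions of all admissible lattices in $V$ lie in a single block $e\le e_\cB$.
If $h\in N(\ts)$, then $t_h$ fixes $\sigma_1$ up to isomorphism.
It therefore fixes $V$, after enlarging the field of definition if necessary, and so it fixes $e$.
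Thus $N_B\subseteq N'$, and the proof is complete.
\end{proof}

\begin{rem}\label{partition}
The components of $\Rep_{\bK}(G)$ are labelled by the pairs $(\ts,a)$, where we identify
\begin{enumerate}[(1)]
\item $(\ts,a)$ with $(\ts',a)$ if $\ts'$ is inertially equivalent to a twist of $\ts$, and
\item $(\ts,a)$ with $(\ts,ah)$ if $h\in N(\ts)$.
\end{enumerate}
By the proof above, we obtain the blocks over $\La$ if we also identify
\begin{enumerate}[(3)]
\item $(\ts,a)$ with $(\ts',a)$ if $\ts$ and $\ts'$ belong to the same block of $\Rep_\La(\tG)$.
\end{enumerate}
The blocks do not split further over the ring of integers $\bar\La$ of $\bK$.
Indeed, a non-zero central idempotent over $\bar\La$ has non-zero reduction to $k$.
The same remark applies to $\tG$.
\end{rem}

\begin{proof}[Proof of Theorem \ref{allprimes}]
Let $e$ be the idempotent attached to a set of complex components of $G$ or $\tG$.
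Its image in the Hecke algebra of an open pro-$p$ subgroup has finitely many conjugates under $\operatorname{Aut}(\CC)$, so it has algebraic coefficients.
Hence $e$ is defined over $\overline\ZZ[1/p]$ if and only if it is defined over $\bar\La$ for every $\ell\ne p$ and every isomorphism $\CC\cong\bK$.
For both groups, the blocks over $\overline\ZZ[1/p]$ are thus the classes of the equivalence relation generated by all these partitions into blocks.

For $G$, Remark \ref{partition} shows that this relation is generated by (1), (2) and the relations (3) for all $\ell$ and all isomorphisms.
The relations (3) together identify $(\ts,a)$ with $(\ts',a)$ whenever $\ts$ and $\ts'$ belong to the same block $B$ of $\tG$ over $\overline\ZZ[1/p]$.
So the blocks of $G$ are indexed by the pairs $(\cB,aN_B)$.
The remaining assertions follow as for $R=\La$.
\end{proof}

\section{Local Langlands in families for $\SL_n(F)$}\label{sec:llif}

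We recall the moduli scheme from \cite{DHKM25}.
Let $W_F\supset I_F\supset P_F$ be the Weil group, the inertia group and the wild inertia group.
A Frobenius element and a generator of tame inertia generate a subgroup $\ZZ[1/q]\rtimes\ZZ$ of $W_F/P_F$.
Let $W_F^0$ be its preimage in $W_F$.
For an open subgroup $Q$ of $P_F$ which is normal in $W_F$, the group $\Delta_Q=W_F^0/Q$ is finitely presented.

The affine $\La$-scheme $\cP_Q(\hG)=\Hom(\Delta_Q,\hG)$ is flat and reduced.
It is open and closed in $\cP_{Q'}(\hG)$ for $Q'\subseteq Q$, and $\cP(\hG)$ is the union of these schemes.
The closed $\hG$-orbits on its $\bK$-points are those of the smooth semisimple homomorphisms $W_F\to\hG(\bK)$.

Let $\varphi_{\ts}$ be the semisimple parameter of $\ts$, normalised as in \cite{HM18}.
This normalisation differs from the unitary one by an unramified twist, which disappears in $\PGL_n$.
We identify characters of $F^\times$ and of $W_F$ in such a way that $\varphi_{\ts\otimes\chi}=\varphi_{\ts}\otimes\chi$.
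The theorem of Helm and Moss \cite{HM18} gives an isomorphism
\begin{equation}\label{HM}
\mathbb L:\cO(\cP(\GL_n))^{\GL_n}\longrightarrow\fZ_\La(\tG),\qquad \mathbb L(f)(\ts)=f(\varphi_{\ts}).
\end{equation}

\begin{lem}\label{torsor}
Pull-back identifies $\cO(\cP(\PGL_n))$ with the ring of functions on $\cP(\GL_n)$ which are invariant under twisting by all smooth characters $W_F\to\bK^\times$.
\end{lem}

\begin{proof}
Let $Y$ be a connected component of $\cP(\PGL_n)$, and let $Y_Q$ be its preimage in $\cP_Q(\GL_n)$.
We claim that for all small enough $Q$, the map $Y_Q\to Y$ is an fppf torsor under $D_Q=\Hom(\Delta_Q,\mathbb G_m)$.
Two lifts of a projective representation differ by a unique character, so we only need to find lifts locally.

By flatness, $Y$ has a $\bK$-point.
Passing to a closed orbit, we find one which comes from a smooth homomorphism $W_F\to\PGL_n(\bK)$.
By Tate's theorem this homomorphism lifts to a smooth representation of $W_F$; see \cite{Hen80}.
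Take $Q$ so small that this lift is trivial on $Q$ and $Y\subseteq\cP_Q(\PGL_n)$.
Write $\Delta=\Delta_Q$.

Cover $Y$ by affine open sets $\operatorname{Spec}A$ over which the images of finitely many generators of $\Delta$ lift to $\GL_n(A)$.
The obstruction to lifting the universal homomorphism lies in the middle term of the exact sequence
\[
0\to\operatorname{Ext}^1(H_1(\Delta,\ZZ),A^\times)\to H^2(\Delta,A^\times)\to\Hom(H_2(\Delta,\ZZ),A^\times)\to0 .
\]
The group $\Delta$ is an extension of $\ZZ[1/q]\rtimes\ZZ$ by a finite $p$-group.
The second homology of $\ZZ[1/q]\rtimes\ZZ$ is the kernel of $q-1$ on $\ZZ[1/q]$, which is zero.
So $H_2(\Delta,\ZZ[1/p])=0$.
As $\Delta$ is finitely presented, $H_2(\Delta,\ZZ)$ is a finite $p$-group.

The images of the obstructions in the right-hand term glue to a morphism from $Y$ to $\Hom(H_2(\Delta,\ZZ),\mathbb G_m)$, which is a finite constant $\La$-scheme.
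This morphism is constant, and it is trivial at the chosen $\bK$-point.
So each obstruction lies in the left-hand term.
Since $H_1(\Delta,\ZZ)$ is finitely generated, the obstruction vanishes after adjoining roots of finitely many units of $A$.
This proves the claim.

It follows that $\cO(Y)=\cO(Y_Q)^{D_Q}$ for all small $Q$.
Since $Y_Q$ is flat and $D_Q$ is diagonalisable, invariance can be tested on $D_Q(\bK)$.
This is the group of smooth characters of $W_F$ that are trivial on $Q$.
The lemma follows on letting $Q$ and $Y$ vary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{llif}]
By Lemma \ref{torsor}, the ring $\cO(\cP(\PGL_n))^{\PGL_n}$ consists of the twist-invariant elements of $\cO(\cP(\GL_n))^{\GL_n}$.
As $\cP(\GL_n)$ is flat and reduced, a $\GL_n$-invariant function is determined by its values at the $\varphi_{\ts}$, and this remains true after extending scalars to $\bK$.
So \eqref{HM} restricts to an isomorphism
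\[
\cO(\cP(\PGL_n))^{\PGL_n}\cong\fE .
\]
Compose it with the map $\fE\to\fZ_\La(G)$ of Proposition \ref{descent}(i).
A function $f$ then acts on each subquotient of $i_P\sigma_a$ by its value at the image of $\varphi_{\ts}$ in $\PGL_n$.
That image is the semisimple parameter of these representations \cite{GK82}, so the correspondence is interpolated.

The composite with the action on a Gelfand--Graev representation is an isomorphism by Proposition \ref{descent}(ii).
Finally, the image of $\fE$ consists of the constant families in Theorem \ref{centre}, and these are the $\tG$-invariant elements.
\end{proof}

\section{The number of blocks covered by a block of $\GL_n(F)$}\label{sec:number}

\subsection{Preliminary results}

Let $I^\ell$ be the kernel of the map from $I_F$ onto its maximal pro-$\ell$ quotient $\ZZ_\ell$.
The blocks of $\Rep_\La(\tG)$ correspond to the classes of $n$-dimensional $\bK$-representations $\mu$ of $I^\ell$ which extend to $W_F$.
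A cuspidal support $\ts$ belongs to the block $B_\mu$ if and only if $\varphi_{\ts}|_{I^\ell}\cong\mu$; see \cite{HM18}.

Let $\tau$ be an irreducible constituent of $\mu$, with multiplicity $m_\tau$ and with stabiliser $W_\tau$ in $W_F$.
The group $W_\tau/I^\ell\cong\ZZ_\ell\rtimes\ZZ$ is topologically generated by elements $s$ and $\phi$ with $\phi s\phi^{-1}=s^{q_\tau}$, where $q_\tau$ is a power of $q$.

The dimension of $\tau$ is prime to $\ell$.
So $\tau$ has a unique extension to $W_\tau\cap I_F$ whose determinant has order prime to $\ell$.
This extension is $W_\tau$-stable, and therefore extends to a representation $\ttau$ of $W_\tau$.
By Clifford theory, the irreducible representations of $W_F$ lying over $\tau$ are the pairwise non-isomorphic representations
\[
\varphi_\xi=\Ind_{W_\tau}^{W_F}(\ttau\otimes\xi),
\]
where $\xi$ runs through the irreducible representations of $W_\tau/I^\ell$.
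Here $\tau$ has multiplicity $\dim\xi$ in $\varphi_\xi$.

If $w\in W_F$ normalises $W_\tau$, we define $u(w)\in\ZZ_\ell^\times$ and $x(w)\in\ZZ_\ell$ by
\[
wsw^{-1}=s^{u(w)},\qquad w\phi w^{-1}=s^{x(w)}\phi .
\]
Thus $u(w)=q^j$ if $w$ induces the $q^j$-th power map on the algebraic closure of the residue field.
Let $c_\tau\geq0$ be the largest integer $c$ such that the order of $q_\tau$ modulo $\ell^c$ is at most $m_\tau$.

\begin{lem}\label{tame}
The element $w$ fixes every irreducible representation of $W_\tau/I^\ell$ of dimension at most $m_\tau$ if and only if
\begin{equation}\label{conditions}
x(w)\in(q_\tau-1)\ZZ_\ell\quad\text{and}\quad u(w)\in\langle q_\tau\rangle\ \text{in}\ (\ZZ/\ell^{c_\tau})^\times .
\end{equation}
\end{lem}

\begin{proof}
Let $\xi$ be irreducible of dimension $d$.
The eigenvalues of $\xi(s)$ form an orbit $\{\theta,\theta^{q_\tau},\dots\}$ of length $d$, where $\theta$ is a root of unity of $\ell$-power order, and $\xi(\phi^d)$ is a scalar.
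The orbit and the scalar determine $\xi$, and all such data occur.
We have $d\le m_\tau$ if and only if $\theta^{\ell^{c_\tau}}=1$.
So the second condition in \eqref{conditions} says exactly that $w$ preserves all the relevant orbits.

Next,
\[
w\phi^dw^{-1}=s^{x(w)(q_\tau^d-1)/(q_\tau-1)}\phi^d .
\]
Since $\theta^{q_\tau^d-1}=1$, the first condition implies that the scalar is preserved.
It is also necessary, as one sees by taking $d=1$ and $\theta$ of order $(q_\tau-1)_\ell$.
\end{proof}

\subsection{The classification}

\begin{thm}\label{formula}
Let $B=B_\mu$.
A character $\chi$ lies in $X_B$ if and only if, for every irreducible constituent $\tau$ of $\mu$, there is $w\in W_F$ which normalises $W_\tau$, satisfies \eqref{conditions} and has ${}^w\ttau\cong\ttau\otimes\chi$.
\end{thm}

\begin{proof}
The representation $\varphi_\xi$ occurs in a semisimple parameter extending $\mu$ if and only if $\dim\xi\le m_\tau$.
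Indeed, the remaining multiplicities can be filled with representations of the form $\Ind\ttau'$, for constituents $\tau'$ of $\mu$.
The local Langlands correspondence commutes with twisting.
So $\chi\in X_B$ if and only if $\varphi_\xi\otimes\chi\cong\varphi_\xi$ for all $\tau$ and all $\xi$ with $\dim\xi\le m_\tau$.

For $\xi=1$, this says that there is $w\in W_F$ with ${}^w\ttau\cong\ttau\otimes\chi$.
Such an element normalises $W_\tau$, because $\tau$ and $\tau\otimes\chi$ have the same stabiliser, and it is unique modulo $W_\tau$.
Given $w$, we have $\varphi_\xi\otimes\chi\cong\varphi_\xi$ if and only if
\[
\ttau\otimes\chi\otimes\xi\cong{}^w\ttau\otimes{}^w\xi,
\]
that is, if and only if ${}^w\xi\cong\xi$.
Now apply Lemma \ref{tame}.
\end{proof}

\begin{rem}
Theorems \ref{blocks} and \ref{formula} give a labelling of the blocks of $\SL_n(F)$ over $k$ and $\La$.
The labels are the pairs consisting of a representation $\mu$ of $I^\ell$ as above, taken up to twist, and a character of the finite group $X_{B_\mu}$.
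The pair $(\mu,\eta)$ labels the block $(\cB,aN_{B_\mu})$, where $\cB$ is the orbit of $B_\mu$ and $\eta(\chi)=\chi(a)$ for $\chi\in X_{B_\mu}$.
By Theorem \ref{llif}, the classes of $\mu$ up to twist also label the connected components of $\cP(\PGL_n)$.
\end{rem}

\begin{rem}
Let $\ell=2$, let $\chi$ have odd order, and suppose that ${}^w\ttau\cong\ttau\otimes\chi$.
Then $w$ has odd order modulo $W_\tau$.
The conditions \eqref{conditions} express that $w$ has trivial image in certain $2$-groups on which $W_\tau$ maps trivially, so they hold automatically.
Thus $\chi\in X_B$ if and only if $\chi$ fixes every $\Ind\ttau$.
This is the exact analogue of the count by elementary divisors in \cite[\S 6]{FLZ}.
\end{rem}

\begin{rem}\label{example}
In general the multiplicities matter.
Let $q$ be odd and of order $4$ modulo $\ell$; for instance, $q=3$ and $\ell=5$.
Let $\tau$ be a tame character of order dividing $2(q-1)$ such that $\tau^{q-1}$ is quadratic.
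Then $W_\tau$ is the Weil group of the unramified quadratic extension, and $q_\tau=q^2$.
The representation $\Ind\ttau$ is fixed by all four characters $\chi$ with $\chi^2=1$.
For the two ramified ones, $w$ is a Frobenius element and $u(w)=q$.

If $\mu=\tau\oplus\tau^q$, then $c_\tau=0$, and $B_\mu$ covers four blocks of $\SL_2(F)$.
If $\mu=2(\tau\oplus\tau^q)$, then $c_\tau\geq1$ and $q\notin\langle q^2\rangle$ modulo $\ell$.
So $B_\mu$ covers only two blocks of $\SL_4(F)$.

On the other hand, let $\rho$ be the supercuspidal $k$-representation of $\GL_2(F)$ attached to the reduction of $\Ind\ttau$.
The restriction of $\rho\boxtimes\rho$ to the corresponding Levi subgroup of $\SL_4(F)$ has four constituents.
By Lemma \ref{split}, no two of them are inertially equivalent.
Hence each of the two blocks contains two inertial classes of supercuspidal pairs.
\end{rem}

\end{document}
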